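\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath,fullpage,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cube}[1]{\{-1,1\}^{#1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\vc}{vc}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Gibbs}{Gibbs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Outlaw distributions and shorter locally decodable codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bri\"et, Dvir and Gopi showed that a distribution over smooth functions on the $n$-dimensional hypercube whose mean is badly approximated by $k$ samples gives a constant-query locally decodable code (LDC) that encodes $\Omega(k)$ bits into $n$ bits. We show that the same hypothesis gives a constant-query LDC that encodes $Gk$ bits into $n/G$ bits, where $G$ grows faster than every power of $\log n$. If the message may shrink to $k^{0.99}$ bits, the rate improves by a power of $k$. Both results hold under a weaker smoothness condition, for which the converse loses only polynomial factors.

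As a consequence we obtain a query hierarchy theorem: every constant-query LDC, linear or not, can be replaced by one with a much longer message and much shorter codewords, at a polynomial cost in the number of queries.
\end{abstract}

\section{Introduction}

A locally decodable code (LDC) protects a message against noise in such a way that any one message bit can be retrieved by probing a few positions of the received word. The notion was isolated by Katz and Trevisan~\cite{KT}, and the basic question about it is how short the codewords can be when the number of probes is a constant. Random codes are of little help here, which makes it desirable to have flexible sufficient conditions for LDCs to exist.

Bri\"et, Dvir and Gopi~\cite{BDG} found such a condition: it is enough that the law of large numbers sets in slowly for some distribution over smooth functions. Their theorem has a converse, so one might expect it to be tight up to constant factors. In this paper we show that it is not. The same distribution gives a code that is better by an unbounded factor in both message length and codeword length. We begin with the definition, writing bits as signs.

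\begin{definition}[Locally decodable code]
Let $\delta,\eta\in(0,1/2]$. A map $C:\cube{k}\to\cube{n}$ is a \emph{$(q,\delta,\eta)$-LDC} if for each $i\in[k]$ there is a randomized algorithm $\cA_i$ that non-adaptively reads at most $q$ positions of its input and satisfies $\Pr[\cA_i(y)=x_i]\ge 1/2+\eta$ whenever $y$ is within Hamming distance $\delta n$ of $C(x)$. We say that $C$ has $k$ \emph{message bits} and \emph{length}~$n$.
\end{definition}

\paragraph{Known results}
With two queries, the exponential length of the Hadamard code cannot be avoided~\cite{KdW}. With three queries, subexponential length was achieved in~\cite{Yek,Efr}, and Ball, Podolskii and Prior~\cite{BPP} recently reached $n=2^{2^{O((\log\log k)^2)}}$. The best lower bounds for constant $q\ge3$ are polynomial, of the form $k\le\tilde O(n^{1-2/q})$~\cite{KdW,AGKM,JM,BHKL}. These bounds are too far apart to separate any two constant query complexities above two.

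There are also general transformations that improve a given code. Distance amplification~\cite{AEL,KMRS,CY} increases~$\delta$. Cohen and Yankovitz~\cite{CY} raise the rate of a linear locally correctable code from $\rho$ to a constant using $q^{\mathrm{poly}(1/\rho)}$ queries, a number that is unbounded for the codes considered here. We know of no earlier transformation that shortens an arbitrary LDC by an unbounded factor while keeping its message length and a constant query complexity. Nor do we know of an improvement to the main theorem of~\cite{BDG}, which we recall next.

\subsection{Shorter LDCs from distributions over smooth functions}

\begin{definition}[Outlaw~\cite{BDG}]
A distribution $\mu$ over functions $\cube{n}\to\R$ with mean $\bar f$ is a \emph{$(k,\eps)$-outlaw} if independent samples $f_1,\dots,f_k$ from $\mu$ satisfy
\[
\E\Big\|\frac1k\sum_{i=1}^k f_i-\bar f\Big\|_\infty\ge\eps .
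\]
\end{definition}

Throughout, $\eps\in(0,1]$. In~\cite{BDG}, a function is called \emph{$1$-smooth} if its Fourier coefficients satisfy $\sum_{S\ni a}|\widehat f(S)|\le1/n$ for each $a\in[n]$. We also require $|\widehat f(\emptyset)|\le1$.\footnote{A bound on the constant term is used implicitly in~\cite{BDG}, and one is needed: a large constant with a random sign is an outlaw for arbitrarily large $k$.}

\begin{theorem}[Bri\"et--Dvir--Gopi]\label{thm:bdg}
If there is a $(k,\eps)$-outlaw over $1$-smooth functions on $\cube{n}$, then there is an $(O(1/\eps),\Omega(\eps),\Omega(\eps))$-LDC with $\Omega(\eps^2k/\log(1/\eps))$ message bits and length~$n$.
\end{theorem}

Our results apply to a larger class, in which characters are replaced by arbitrary juntas.

\begin{definition}[Junta-smooth functions]
A function $f:\cube{n}\to\R$ is \emph{junta-smooth} if it can be written as $f=\sum_{S\subseteq[n]}f_S$, where $f_S$ depends only on the coordinates in $S$, $|f_\emptyset|\le1$, and
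\[
\sum_{S\ni a}\|f_S\|_\infty\le\frac1n\qquad\text{for every }a\in[n].
\]
It has \emph{order} $q$ if this can be done using only sets of size at most $q$.
\end{definition}

The Fourier expansion shows that a $1$-smooth function of degree $q$ is junta-smooth of order~$q$. We can now state the main result.

\begin{theorem}[Main theorem]\label{thm:main}
For every $\eps$ there are $c>0$ and $n_0$ with the following property. Let $n\ge n_0$ and
\[
G=2^{2^{(\log\log n)^c}} .
\]
If there is a $(k,\eps)$-outlaw over junta-smooth functions on $\cube{n}$, then there is an $(O(\eps^{-10}),10^{-3},2/5)$-LDC with at least $Gk$ message bits and length at most $n/G$.
\end{theorem}

The factor $G$ eventually exceeds every power of $\log n$, and the distance and success probability no longer depend on $\eps$. The codes of~\cite{BPP} enter only in determining the size of $G$. With the Hadamard code in their place, the proof still gives a gain that tends to infinity with $k$ (Theorem~\ref{thm:general}). By giving up a little in message length we get a polynomial gain, with no appeal to~\cite{BPP}.

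\begin{theorem}\label{thm:poly}
For every $\eps$ and $A\ge2$ there are $c>0$ and $k_0$ with the following property. If $k\ge k_0$ and there is a $(k,\eps)$-outlaw over junta-smooth functions on $\cube{n}$, then for some $M\in[k^c,k^{1/A}]$ there is an $(O(\eps^{-10}),10^{-3},2/5)$-LDC with at least $k/M$ message bits and length at most $n/M^A$.
\end{theorem}

This code has rate at least $k^{1+c}/n$, against $\Omega_\eps(k/n)$ in Theorem~\ref{thm:bdg}. If $k\ge n^\alpha$ with $\alpha\in(0,1]$, then taking $A=2/\alpha$ gives a code with $l\ge\sqrt k$ message bits and length $N$ such that $l\ge MN^\alpha\ge N^{(1+c)\alpha}$. So the exponent itself improves.

Both theorems use more queries than Theorem~\ref{thm:bdg}, and their exponents $c$ are very small. At the original query complexity we have the following simpler result. It improves the advantage from $\eps$ to $\sqrt\eps$ and removes the logarithm; the latter is a direct application of a theorem of Rudelson and Vershynin~\cite{RV}.

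\begin{theorem}\label{thm:few}
If there is a $(k,\eps)$-outlaw over junta-smooth functions on $\cube{n}$, then there is an $(O(1/\eps),\Omega(\eps),\Omega(\sqrt\eps))$-LDC with $\Omega(\eps^2k)$ message bits and length $n$. If the functions have order $q$, there is also a $(q,\Omega(\eps),\Omega(\eps))$-LDC with these lengths.
\end{theorem}

The converse in~\cite{BDG} loses a factor $2^{q/2}$ in $\eps$. For junta-smooth functions this loss disappears.

\begin{theorem}\label{thm:converse}
A $(q,\delta,\eta)$-LDC with $k$ message bits and length $n$ gives a $(k,\delta\eta/(2q))$-outlaw over junta-smooth functions of order $q$ on $\cube{n}$.
\end{theorem}

\paragraph{A query hierarchy}
Combining Theorems~\ref{thm:converse} and~\ref{thm:main} gives a statement about codes alone.

\begin{corollary}\label{cor:hierarchy}
For all $q,\delta,\eta$ there are $q'=O((q/\delta\eta)^{10})$ and $c>0$ such that the following holds for all large $n$, with $G$ as in Theorem~\ref{thm:main}. If there is a $(q,\delta,\eta)$-LDC with $k$ message bits and length $n$, then there is a $(q',10^{-3},2/5)$-LDC with at least $Gk$ message bits and length at most $n/G$.
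\end{corollary}

Thus no constant number of queries is asymptotically as good as all larger constants, even though the optimal length is unknown for every $q\ge3$. The corollary does not produce codes of polynomial length.

\subsection{Techniques}

As in~\cite{BDG}, we begin by symmetrizing the outlaw into $k$ decoders that work on average, and we finish by passing to a shattered set of message indices. The new step lies between these two. It deletes almost all coordinates.

\paragraph{Fixing and puncturing}
Here is the idea in the simplest case. Suppose that each bit $x_i$ equals the product of the codeword over any edge of a $q$-uniform perfect matching. If we fix half of the message bits, their edges become parity checks, and every coordinate lies in $k/2$ of them. Now keep each coordinate with probability $p$. If the checks through a coordinate are otherwise disjoint, about $kp^{q-1}/2$ of them have all their other coordinates kept. So even for $p$ near $k^{-1/(q-1)}$, a decoder for an unfixed bit can recompute the coordinates it needs from those that remain.

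Random subsets of coordinates were used for lower bounds in~\cite{KT}. Splitting the message indices and eliminating variables by means of other constraints are also familiar from lower bounds~\cite{AGKM,KM}. We use these ideas to construct a code, and must deal with two obstacles.

\paragraph{From approximate to usable checks}
An outlaw provides no exact checks, only a small bias on average. We therefore encode a message by a product distribution that maximizes this bias plus a small multiple of the entropy. A maximizer satisfies mean-field equations, of the kind studied in~\cite{EG}: the law of each coordinate is a Lipschitz function of an average over all constraints containing it. That average can be estimated from the fixed message bits and the kept coordinates.

\paragraph{From overlapping to disjoint checks}
The checks through a coordinate may overlap heavily. Following the treatment of heavy tuples in~\cite{GKM,AGKM}, we turn groups of coordinates that often occur together into new variables. Pigeonholing over scales ensures that the remaining overlaps are tiny compared with the number of new variables per coordinate. The resulting code is very short, but its distance is small. The scales can be spread so far apart that restoring the distance costs much less than puncturing saved.

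\subsection{Organization}
Section~\ref{sec:prelim} collects the results we quote. Section~\ref{sec:main} derives Theorems~\ref{thm:main} and~\ref{thm:poly} from three lemmas. Section~\ref{sec:avg} converts average-case decoders into LDCs and proves Theorem~\ref{thm:few}. Section~\ref{sec:short} proves the central shortening lemma, and Section~\ref{sec:dist} proves the other two. Section~\ref{sec:converse} proves Theorem~\ref{thm:converse}.

\section{Preliminaries}\label{sec:prelim}

The notation $O(\cdot)$ and $\Omega(\cdot)$ hides absolute constants, $\log$ has base two, and $\E_x$ averages over a uniform sign vector $x$. Fixing message bits turns an LDC into one with fewer message bits and otherwise equal parameters. A \emph{$(Q,\sigma)$-smooth decoder} on $\cube{N}$ is a randomized algorithm that outputs a sign, non-adaptively reads at most $Q$ positions, and reads any given position with probability at most $\sigma/N$.

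\begin{theorem}[\cite{KT}]\label{thm:kt}
A $(q,\delta,\eta)$-LDC $C$ has $(q,q/\delta)$-smooth decoders $\cA_i$ such that $\Pr[\cA_i(C(x))=x_i]\ge1/2+\eta$ for all $x$ and $i$.
\end{theorem}

For $T\subseteq[-1,1]^k$, let $\vc(T,\tau)$ be the largest size of a set $I\subseteq[k]$ for which there is a $\theta\in[-1,1]^I$ such that every $x\in\cube{I}$ has a $v\in T$ with $x_i(v_i-\theta_i)\ge\tau/2$ for all $i\in I$. The next statement is \cite[Theorem~1.2]{RV} combined with Dudley's entropy bound. It sharpens the inequality of~\cite{MV} used in~\cite{BDG}.

\begin{theorem}[Rudelson--Vershynin]\label{thm:rv}
There is an absolute constant $K\ge1$ such that every $T\subseteq[-1,1]^k$ satisfies
\[
\E_x\sup_{v\in T}\langle x,v\rangle\le K\sqrt k\int_0^2\sqrt{\vc(T,\tau)}\,d\tau .
\]
\end{theorem}

By \cite[Theorems~3 and~25]{BPP}, there are binary codes for $M$-bit messages, of length $2^{2^{O((\log\log M)^2)}}$, whose non-adaptive three-query decoders succeed with probability at least $3/4-3\delta-o(1)$ when a $\delta$ fraction is corrupted. A majority vote over constantly many runs gives the form we need.

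\begin{theorem}[Ball--Podolskii--Prior]\label{thm:bpp}
For every $M$ there is an $(O(1),1/50,2/5)$-LDC with $M$ message bits and length at most $2^{2^{O((\log\log(M+4))^2)}}$.
\end{theorem}

\begin{theorem}[\cite{MSS}]\label{thm:mss}
For all $N\ge1$ and $D\ge3$ there is a $D$-regular bipartite multigraph with $N$ vertices on each side whose nontrivial singular values are at most $2\sqrt{D-1}$.
\end{theorem}

Finally, fix $\lambda>0$. For a real function $h$ on a finite set, $\Gibbs(h)$ is the distribution proportional to $e^{h/\lambda}$. It is the unique distribution $\nu$ maximizing $\E_\nu h+\lambda\Ent(\nu)$, where $\Ent$ is entropy in nats. The pointwise ratio of $\Gibbs(h)$ to $\Gibbs(h')$ is at least $e^{-2\|h-h'\|_\infty/\lambda}$, so their total variation distance satisfies
\begin{equation}\label{eq:gibbs}
\Delta\big(\Gibbs(h),\Gibbs(h')\big)\le 2\|h-h'\|_\infty/\lambda .
\end{equation}

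\section{From outlaws to shorter LDCs}\label{sec:main}

From now on $d=\lceil16/\eps\rceil$. Summing the smoothness condition over $a$ shows that a junta-smooth function satisfies
\begin{equation}\label{eq:total}
\sum_S|S|\,\|f_S\|_\infty\le1 .
\end{equation}

\begin{definition}[Wide family]
A \emph{wide family} is a sequence of junta-smooth functions $f_i=\sum_{1\le|S|\le d}f_{i,S}$, $i\in[k]$, on $\cube{n}$ whose \emph{width} $\E_x\max_z\frac1k\sum_ix_if_i(z)$ is at least $1/d$.
\end{definition}

The first lemma is the symmetrization and truncation argument of~\cite{BDG}.

\begin{lemma}\label{lem:sym}
If $k\ge64/\eps^2$, then a $(k,\eps)$-outlaw over junta-smooth functions gives a wide family of $k$ functions. If the outlaw is supported on functions of order $q$, the family has order $q$.
\end{lemma}

\begin{proof}
Let $f_i,f_i'$ be independent samples. By Jensen's inequality and the symmetry of $f_i-f_i'$,
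\[
\eps k\le\E\Big\|\sum_i(f_i-f_i')\Big\|_\infty=\E\Big\|\sum_ix_i(f_i-f_i')\Big\|_\infty\le2\,\E\Big\|\sum_ix_if_i\Big\|_\infty .
\]
So we can fix $f_1,\dots,f_k$ such that $F_x=\frac1k\sum_ix_if_i$ has $\E_x\|F_x\|_\infty\ge\eps/2$. Let $W$ be their width. For any point $z_0$ we have $\|F_x\|_\infty\le|F_x(z_0)|+\max F_x+\max(-F_x)$. Since $|f_i|\le2$, this gives $\eps/2\le2/\sqrt k+2W$, and so $W\ge\eps/8\ge2/d$. Removing the constant terms leaves the width unchanged. By~\eqref{eq:total}, removing the terms with $|S|>d$ lowers it by at most $1/d$.
\end{proof}

The main work is in the following lemma, proved in Section~\ref{sec:short}. Put $\Gamma_d=2^{d+1}d\,(800d^2)^3$.

\begin{lemma}[Shortening]\label{lem:short}
Given a wide family of $k$ functions on $\cube{n}$ and reals $1\le t_0<t_1<\dots<t_{d^2}\le k$, there are consecutive terms $t<t'$ of this sequence for which the following holds with $m=(d^2t)^d$. For every $p\in(0,1]$ such that
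\begin{equation}\label{eq:gap}
t'\ge\Gamma_d\,m\,p^{-d},
\end{equation}
there is an $\big(O(d^7),\Omega(d^{-10}/m),\Omega(1/d)\big)$-LDC with $\Omega(k/d^2)$ message bits and length at most $64d^2pmn$.
\end{lemma}

We have two ways to restore the distance, both proved in Section~\ref{sec:dist}. The first is paid for in length and the second in message bits.

\begin{lemma}[Concatenation]\label{lem:concat}
Let $C$ be a $(Q,\delta,\eta)$-LDC with $l$ message bits and length $N$, and let $u\ge1$ be an integer. Let $C_0$ be a $(q_0,1/50,2/5)$-LDC with $u\lceil80/\delta\rceil$ message bits and length $L$. Then there is an $\big(O(q_0Q\eta^{-2}\log(Q/\eta)),10^{-3},2/5\big)$-LDC with $ul$ message bits and length $NL$.
\end{lemma}

\begin{lemma}[Merging]\label{lem:merge}
A $(Q,\delta,\eta)$-LDC with $l\ge2/\delta$ message bits and length $N$ gives a $(Q,\eta^2/(48Q^2),\eta/2)$-LDC with at least $\delta l/8$ message bits and length at most $2N$.
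\end{lemma}

We first prove a version of the main theorem that accepts any family of inner codes.

\begin{theorem}\label{thm:general}
Let $\Lambda:[1,\infty)\to[1,\infty)$ be nondecreasing with $\Lambda(M)\ge M$. Suppose that for each integer $M$ there is a $(q_0,1/50,2/5)$-LDC with $M$ message bits and length at most $\Lambda(M)$. Put $\Phi(t)=\Lambda(t^{d+2})^{2d+1}$. Let $G$ be sufficiently large in terms of $\eps$, and suppose that the $d^2$-fold iterate of $\Phi$ satisfies $\Phi^{(d^2)}(G)\le k$. Then a $(k,\eps)$-outlaw over junta-smooth functions on $\cube{n}$ gives an $(O(q_0\eps^{-10}),10^{-3},2/5)$-LDC with at least $Gk$ message bits and length at most $n/G$.
\end{theorem}

\begin{proof}
Apply Lemmas~\ref{lem:sym} and~\ref{lem:short} with $t_j=\Phi^{(j)}(G)$, obtaining $t$, $t'=\Phi(t)$ and $m=d^{2d}t^d$. As $t\ge G$ is large, $t^{d+1}$ exceeds $m$ by any required factor depending only on $d$. Let $L=\Lambda(t^{d+2})\ge t^{d+2}$ and $p=L^{-2}$. Then $t'=Lp^{-d}$, so~\eqref{eq:gap} holds. We get a code with $l=\Omega(k/d^2)$ message bits and $\delta=\Omega(d^{-10}/m)$.

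Apply Lemma~\ref{lem:concat} with $u=\lceil Gk/l\rceil$. The inner code needs $O(d^{12}mG)\le t^{d+2}$ message bits, so it can be chosen of length at most $L$. The final code has at least $Gk$ message bits, makes $O(q_0d^9\log d)$ queries, and has length at most
\[
64d^2pmn\cdot L=\frac{64d^2m}{L}\,n\le\frac nt\le\frac nG . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Lambda$ from Theorem~\ref{thm:bpp}. For $t$ large in terms of $\eps$ we then have $\log\log\Phi(t)\le(\log\log t)^3$. Write $\ell=\log\log n$ and let $c=3^{-d^2-1}$. Since $\log\log G=\ell^c$, we get $\log\log\Phi^{(d^2)}(G)\le\ell^{1/3}$.

If $k\ge2^{2^{\ell^{1/3}}}$, then Theorem~\ref{thm:general} applies. Otherwise $\lceil Gk\rceil\le2^{2^{\ell^{1/3}+1}}$, and Theorem~\ref{thm:bpp} itself encodes this many bits with length $2^{2^{O(\ell^{2/3})}}\le\sqrt n\le n/G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
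Let $E=(d+1)(Ad+d+1)$ and $c=E^{-d^2}$. Apply Lemmas~\ref{lem:sym} and~\ref{lem:short} with $t_j=k^{cE^j}$, obtaining $t$, $t'=t^E$ and $m$. Put $M=t^{d+1}$ and $p=M^{-A-1}$. Then $M\ge k^c$ and $M^A\le t'\le k$. For large $k$, the ratio $M/m$ exceeds any required function of $d$. In particular $t'=Mp^{-d}$ satisfies~\eqref{eq:gap}, and the resulting code has enough message bits for Lemma~\ref{lem:merge}.

That lemma gives an $(O(d^7),\Omega(d^{-16}),\Omega(1/d))$-LDC with $\Omega(d^{-12}k/m)\ge k/M$ message bits and length at most $128d^2mn/M^{A+1}$. Now apply Lemma~\ref{lem:concat} with $u=1$ and a Hadamard code as $C_0$. This multiplies the length by a factor depending only on $d$, so the length is at most $n/M^A$.
\end{proof}

\section{From average-case decoders to LDCs}\label{sec:avg}

The next lemma follows the average-case reduction of~\cite{BDG}, with Theorem~\ref{thm:rv} as its input.

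\begin{lemma}\label{lem:avg}
Let $I\subseteq[k]$, $\sigma\ge1$ and $\gamma\in(0,1]$. For $i\in I$, let $\cA_i$ be a $(Q,\sigma)$-smooth decoder on $\cube{N}$ with mean output $\phi_i(y)$. If
\[
\E_x\max_y\sum_{i\in I}x_i\phi_i(y)\ge\gamma k,
\]
then there is a $(Q,\Omega(\gamma/\sigma),\Omega(\gamma))$-LDC with $\Omega(\gamma^2k)$ message bits and length $N$. Each of its decoders runs a fixed $\cA_i$ with probability $1/2$ and otherwise reads nothing.
\end{lemma}

\begin{proof}
Let $T=\{(\phi_i(y))_{i\in I}:y\in\cube{N}\}$ and $\tau=\gamma/(2K)$. Splitting the integral in Theorem~\ref{thm:rv} at $\tau$ gives $\gamma k\le K\tau k+2K\sqrt{k\vc(T,\tau)}$, so $\vc(T,\tau)=\Omega(\gamma^2k)$. Take $I'\subseteq I$ and $\theta$ witnessing this. For $x\in\cube{I'}$, choose $C(x)$ such that $x_i(\phi_i(C(x))-\theta_i)\ge\tau/2$ for all $i\in I'$.

To decode $x_i$, run $\cA_i$ with probability $1/2$, and otherwise output a sign with mean $-\theta_i$. The mean output on $y$ is $(\phi_i(y)-\theta_i)/2$. Corrupting a $\tau/(8\sigma)$ fraction of the positions changes $\phi_i$ by at most $\tau/4$. The decoder is therefore correct with probability at least $1/2+\tau/16$.
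\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
If $k<64/\eps^2$, use the repetition code on one bit. Otherwise take the wide family from Lemma~\ref{lem:sym}. Let $\cA_i$ choose $S$ with probability $\|f_{i,S}\|_\infty$, read $y$ on $S$, and output a sign with mean $f_{i,S}(y)/\|f_{i,S}\|_\infty$. With the remaining probability it outputs a uniform sign. This decoder is $(d,1)$-smooth and has mean $f_i$. By~\eqref{eq:total} it reads at most one position in expectation. Lemma~\ref{lem:avg} gives a $(d,\Omega(1/d),\Omega(1/d))$-LDC with $\Omega(\eps^2k)$ message bits whose decoders also read at most one position in expectation. For functions of order $q$ they never read more than $q$, which proves the second claim.

For the first claim we use stratified repetition. Represent the query set of a decoder as $S(\omega)$, where $\omega\in[0,1]$ is uniform and $|S(\omega)|$ is nonincreasing. Make $r$ independent runs, the $j$th with $\omega$ uniform in $[(j-1)/r,j/r]$. The first run reads at most $d$ positions, and each later run reads at most the average of $|S(\omega)|$ over the preceding interval. So at most $d+r$ positions are read in total.

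Independently replace each output by a uniform sign with probability $1/2$, and call the results $Y_1,\dots,Y_r$. On any word within the decoding radius, these are independent signs of variance at least $3/4$ with $x_i\sum_j\E Y_j=\Omega(r/d)$. For $r\ge d$, the Berry--Esseen theorem gives
\[
\Pr\Big[x_i\sum_jY_j>0\Big]\ge\frac12+\Omega\Big(\frac1{\sqrt d}\Big)-O\Big(\frac1{\sqrt r}\Big).
\]
Take $r$ to be a large constant multiple of $d$ and output the majority.
\end{proof}

\section{From wide families to short codes}\label{sec:short}

In this section we prove Lemma~\ref{lem:short}. Set
\[
\lambda=\frac1{4d},\qquad\beta=\frac1{800d^2},\qquad s=\frac{2d}{\beta^2}=O(d^5),
\]
and write $w_i(S)=\|f_{i,S}\|_\infty$ and $w(S)=\frac1k\sum_iw_i(S)$.

\subsection{Clusters}

For distinct $a,b\in[n]$ let $w(a,b)=\sum_{S\supseteq\{a,b\}}w(S)$. Smoothness gives $\sum_{b\ne a}w(a,b)\le d/n$ for every $a$, so the sum over all unordered pairs is at most $d/2$. There are $d^2$ choices of consecutive terms $t<t'$. For one of them, the pairs with
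\begin{equation}\label{eq:band}
\frac1{t'n}<w(a,b)\le\frac1{tn}
\end{equation}
have total weight at most $1/(2d)$. Fix this choice, and let $p$ satisfy~\eqref{eq:gap}. Let $\cS$ consist of the sets with $w(S)>0$ that contain no pair satisfying~\eqref{eq:band}. Discard all terms $f_{i,S}$ with $S\notin\cS$. The width remains at least $1/(2d)$. From now on, $S$ ranges over $\cS$.

Let $H$ be the graph on $[n]$ formed by the pairs with $w(a,b)>1/(tn)$. Its degrees are at most $dt$. Let $\cP(S)$ be the partition of $S$ into the connected components of the induced graph $H[S]$. We call these components \emph{clusters}, and write $\cB=\bigcup_S\cP(S)$. Put
\[
w_i[B]=\sum_{S:\,B\in\cP(S)}w_i(S),\qquad w[B]=\frac1k\sum_iw_i[B]>0 .
\]
We claim that
\begin{equation}\label{eq:clusters}
|\cB|\le mn,\qquad w_i[B]\le\frac1n,\qquad\sum_B|B|\,w[B]\le1,
\end{equation}
and that for distinct clusters $B,B'$,
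\begin{equation}\label{eq:light}
\sum_{S:\,B,B'\in\cP(S)}w(S)\le\frac1{t'n}.
\end{equation}
A connected set of size at most $d$ can be grown from any of its vertices, with at most $d^2t$ choices at each step. Hence each vertex lies in at most $(d^2t)^d=m$ clusters. The other two parts of~\eqref{eq:clusters} follow from smoothness and~\eqref{eq:total}. If the sum in~\eqref{eq:light} is nonempty, pick $a\in B$ and $b\in B'$. This pair is not an edge of $H$ and does not satisfy~\eqref{eq:band}, so the sum is at most $w(a,b)\le1/(t'n)$.

A \emph{configuration} $\xi$ assigns a string $\xi_B\in\cube{B}$ to each cluster. Overlapping clusters are not required to agree. Let $g_{i,S}(\xi)$ be the value of $f_{i,S}$ on the assignment to $S$ formed by the strings $\xi_B$, $B\in\cP(S)$. Put $g_i=\sum_Sg_{i,S}$ and $F_x=\frac1k\sum_ix_ig_i$. Every point of $\cube{n}$ induces a configuration, so $\E_x\max_\xi F_x(\xi)\ge1/(2d)$.

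\subsection{A self-consistent encoding}

For each $x\in\cube{k}$, fix a product distribution $\nu^x=\prod_B\nu_B^x$ on configurations that maximizes
\[
\E_{\xi\sim\nu}F_x(\xi)+\lambda\sum_Bw[B]\Ent(\nu_B).
\]
By~\eqref{eq:clusters}, the second term lies in $[0,\lambda]$. Comparing with point masses gives
\begin{equation}\label{eq:value}
\E_x\E_{\xi\sim\nu^x}F_x(\xi)\ge\frac1{2d}-\lambda=\frac1{4d}.
\end{equation}

Fix a cluster $B$. A \emph{check} for $B$ is a pair $e=(j,S)$ with $B\in\cP(S)$ and $w_j(S)>0$. For $u\in\cube{B}$, let $\xi^{B\to u}$ be $\xi$ with $\xi_B$ replaced by $u$, and define
\[
\alpha_e=\frac{w_j(S)}{k\,w[B]},\qquad
v_e(u)=\frac{x_j\,g_{j,S}(\xi^{B\to u})}{w_j(S)},\qquad
h_B(u)=\sum_e\alpha_e\,\E_{\xi\sim\nu^x}v_e(u).
\]
The $\alpha_e$ sum to one and $|v_e|\le1$. If all other factors of $\nu^x$ are held fixed, the objective equals $w[B]\big(\E_{\nu_B}h_B+\lambda\Ent(\nu_B)\big)$ plus a constant. Optimality therefore gives
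\begin{equation}\label{eq:fixed}
\nu_B^x=\Gibbs(h_B).
\end{equation}

\subsection{Recovering deleted clusters}

Draw $x$ uniformly and $\xi\sim\nu^x$. Independently, form $J\subseteq[k]$ by including each index with probability $1/2$, and form $R\subseteq\cB$ by including each cluster with probability $p$. The message bits $x_J$ will be fixed, and only the clusters in $R$ will be stored.

A check $e=(j,S)$ for $B$ is \emph{available} if $j\in J$ and $\cP(S)\setminus\{B\}\subseteq R$. In that case the function $v_e$ can be computed from $x_J$ by reading at most $d$ bits of $\xi_R$. Put
\[
\omega_e=\alpha_e\,\frac{\mathbf 1[e\text{ is available}]}{\Pr[e\text{ is available}]},\qquad Z_B=\sum_e\omega_e .
\]
Call $B$ \emph{negligible} if $w[B]<\beta/(mn)$. By~\eqref{eq:clusters}, the negligible clusters have total weight at most~$\beta$.

To \emph{recover} $B$, proceed as follows. If $B$ is negligible or $Z_B=0$, set $\tilde h_B=0$. Otherwise draw $s$ independent checks with probabilities $\omega_e/Z_B$, and let $\tilde h_B$ be the average of their functions $v_e$. Output a sample from $\Gibbs(\tilde h_B)$. Let $\tilde\nu_B$ be the law of the output given $J,x_J,R$ and $\xi_R$.

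\begin{lemma}\label{lem:recover}
We have $\E\sum_Bw[B]\,\Delta(\tilde\nu_B,\nu_B^x)\le25d\beta$.
\end{lemma}

\begin{proof}
Condition on $x$ and fix a cluster $B$ that is not negligible. Put $\hat h_B=\sum_e\omega_ev_e$. Since $(J,R)$ is independent of $\xi$, we have $\E\hat h_B(u)=h_B(u)$ and $\E Z_B=1$.

We next bound the variances. A check is available with probability at least $p^d/2$, so $\E\omega_e^2\le2p^{-d}\alpha_e^2$. By Cauchy--Schwarz, the covariance of $\omega_ev_e(u)$ and $\omega_{e'}v_{e'}(u)$ is at most $2p^{-d}\alpha_e\alpha_{e'}$. Because $\nu^x$ is a product distribution, these two variables are independent unless $e$ and $e'$ have the same index $j$ or share a cluster other than $B$. For fixed $e$, by~\eqref{eq:clusters}, \eqref{eq:light} and $t'\le k$, the sum of $\alpha_{e'}$ over such $e'$ is at most
\[
\frac1{w[B]}\Big(\frac1{kn}+\frac{d-1}{t'n}\Big)\le\frac{dm}{\beta t'} .
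\]
Hence, using~\eqref{eq:gap} and $\Gamma_d=2^{d+1}d\beta^{-3}$,
\[
\operatorname{Var}\hat h_B(u)\le\frac{2dm\,p^{-d}}{\beta t'}\le2^{-d}\beta^2 .
\]
The same bound holds for $\operatorname{Var}Z_B$. As there are at most $2^d$ strings $u$, it follows that $\E\|\hat h_B-h_B\|_\infty\le\beta$ and $\E|Z_B-1|\le\beta$.

Let $h_B'=\hat h_B/Z_B$, with $h_B'=0$ when $Z_B=0$. Then $\|h_B'\|_\infty\le1$ and $\hat h_B=Z_Bh_B'$, so $\|h_B'-\hat h_B\|_\infty\le|Z_B-1|$. Given $J,R,\xi$ with $Z_B>0$, the function $\tilde h_B$ is an average of $s$ independent $[-1,1]$-valued functions with mean $h_B'$. Hoeffding's lemma and the usual maximal inequality give
\[
\E\|\tilde h_B-h_B'\|_\infty\le\sqrt{2\ln(2^{d+1})/s}\le\beta .
\]
Altogether $\E\|\tilde h_B-h_B\|_\infty\le3\beta$. By~\eqref{eq:gibbs}, \eqref{eq:fixed} and the convexity of $\Delta$, we get $\E\Delta(\tilde\nu_B,\nu_B^x)\le6\beta/\lambda=24d\beta$. Summing with weights $w[B]$ and adding $\beta$ for the negligible clusters proves the lemma.
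\end{proof}

\subsection{The punctured code}

\begin{proof}[Proof of Lemma~\ref{lem:short}]
Given $J,x_J,R$, define a decoder $\cA_i$ with access to $\xi_R$. It chooses $S$ with probability $w_i(S)$ and recovers the clusters of $\cP(S)$ independently. It then outputs a sign whose mean is $g_{i,S}/w_i(S)$ evaluated at the recovered strings. With the remaining probability it outputs a uniform sign. The decoder is non-adaptive and reads at most $Q=sd^2=O(d^7)$ bits.

Its mean output $\phi_i(\xi_R)$ is the expectation of $g_i$ under $\prod_B\tilde\nu_B$. Total variation distance is subadditive over products, so
\[
\big|\phi_i(\xi_R)-\E_{\nu^x}g_i\big|\le2\sum_Bw_i[B]\,\Delta(\tilde\nu_B,\nu_B^x).
\]
Let $Y=\frac1k\sum_{i\notin J}x_i\phi_i(\xi_R)$. The set $J$ is independent of $x$, and $\nu^x$ depends only on $x$. Thus~\eqref{eq:value} and Lemma~\ref{lem:recover} give
\[
\E Y\ge\frac12\cdot\frac1{4d}-50d\beta=\frac1{16d}.
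\]
We have $Y\le1$, and by Markov's inequality $|R|>32dpmn$ with probability at most $1/(32d)$. So we can fix $J,x_J,R$ such that $|R|\le32dpmn$ and the conditional expectation of $Y$ is at least $1/(32d)$. The bits indexed by $I=[k]\setminus J$ are still uniform, and therefore
\begin{equation}\label{eq:punctured}
\E_{x_I}\max_{\xi_R}\sum_{i\in I}x_i\phi_i(\xi_R)\ge\frac k{32d}.
\end{equation}
In particular, some decoder reads something with positive probability.

It remains to make the decoders smooth. For $B'\in R$, let $\rho_B(B')$ be the probability that recovering $B$ reads $\xi_{B'}$, and let $\pi(B')=\sum_Bw[B]\rho_B(B')$. Then $\sum_{B'}\pi(B')\le sd$. Negligible clusters cause no reads, and all other clusters satisfy $w_i[B]\le1/n\le(m/\beta)w[B]$. Hence each $\cA_i$ reads $\xi_{B'}$ with probability at most $(m/\beta)\pi(B')$.

Write down $\lceil|R|\pi(B')/(sd)\rceil$ copies of each string $\xi_{B'}$, and let a decoder that needs this string read a uniformly random copy. The resulting word has length
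\[
N\le2d|R|\le64d^2pmn .
\]
Any given bit is read with probability at most $msd/(\beta|R|)\le\sigma/N$, where $\sigma=2Qm/\beta=O(d^9m)$. The decoders are now $(Q,\sigma)$-smooth on $\cube{N}$, and their mean outputs on the words just described are unchanged. By~\eqref{eq:punctured}, Lemma~\ref{lem:avg} applies with $\gamma=1/(32d)$ and gives the required code.
\end{proof}

\section{From small distance to constant distance}\label{sec:dist}

Lemma~\ref{lem:concat} is a variant of the distance amplification of~\cite{AEL,KMRS,CY}. We include the proof because we need it for nonlinear codes and for several codewords at once.

\begin{proof}[Proof of Lemma~\ref{lem:concat}]
Let $D=\lceil80/\delta\rceil$ and take the graph of Theorem~\ref{thm:mss}, identifying its left side with the positions of $C$. Split the message into $u$ parts and encode each with $C$. For each right vertex, collect the bits of all $u$ codewords at its $D$ neighbors, and encode them with $C_0$ to form a block. The new codeword consists of these $N$ blocks.

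Suppose that at most a $10^{-3}$ fraction of it is corrupted. Call a block bad if more than $1/50$ of it is corrupted. The fraction $b$ of bad blocks is at most $1/20$. Let $\psi(a)$ be the fraction of edges at a left vertex $a$ that lead to bad blocks. The singular value bound gives $\E_a(\psi(a)-b)^2\le4b/D\le1/(5D)$. Hence the set $X=\{a:\psi(a)>1/10\}$ has density at most $80/D\le\delta$.

To read position $a$ of one of the $u$ codewords, follow a random edge at $a$ and run the decoder of $C_0$ on that block. For $a\notin X$ this succeeds with probability at least $0.81$. A majority over $O(\log(Q/\eta))$ trials reduces the error to $\eta/(2Q)$. Run the decoder of $C$, answering its queries in this way.

For the analysis, sample in advance the answers at all positions of $X$. Together with the true bits outside $X$, they form a word within distance $\delta N$ of the codeword, independent of the coins of the decoder of $C$. That decoder sees this word except with probability $\eta/2$, so it is correct with probability at least $1/2+\eta/2$. A majority over $O(\eta^{-2})$ repetitions raises this to $9/10$.
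\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Take the decoders of Theorem~\ref{thm:kt}. Let $\pi_i(a)\le Q/(\delta N)$ be the probability that decoder $i$ reads position $a$, and let $\bar\pi$ be the average of the $\pi_i$. Replace position $a$ by $\max\{1,\lceil N\bar\pi(a)/Q\rceil\}$ copies, of which a decoder reads a random one. The length is now at most $2N$, and the new probabilities satisfy $\bar\pi\le Q/N$ and $\pi_i\le Q/(\delta N)$. Since $\|\pi_i\|_1\le Q$, we get $\|\bar\pi\|_2^2\le Q^2/N$ and $\|\pi_i\|_2^2\le Q^2/(\delta N)$.

Let $g=\lceil1/\delta\rceil$, and choose $\lfloor l/g\rfloor$ disjoint groups of $g$ message indices uniformly at random. For each group $U$, the vector $\pi_U=\frac1g\sum_{i\in U}\pi_i$ satisfies
\[
\E\|\pi_U\|_2^2\le\frac1g\max_i\|\pi_i\|_2^2+\frac l{l-1}\|\bar\pi\|_2^2\le\frac{3Q^2}N .
\]
So for some choice, at least half of the groups have $\|\pi_U\|_2^2\le6Q^2/N$. There are at least $\delta l/8$ such groups. Assign one new message bit to each, copy it to every index in the group, and set all other indices to $1$. To decode, run the decoder of a random index in the group. By Cauchy--Schwarz, it meets a given $\delta'$ fraction of the positions with probability at most $\sqrt{2\delta'N}\,\|\pi_U\|_2\le Q\sqrt{12\delta'}$. For $\delta'=\eta^2/(48Q^2)$ this is $\eta/2$.
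\end{proof}

\section{From LDCs to outlaws}\label{sec:converse}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $C$ be the code, take the decoders $\cA_i$ of Theorem~\ref{thm:kt}, and put $f_i(y)=(\delta/q)\,\E\cA_i(y)$. Splitting the expectation according to the query set shows that $f_i$ is junta-smooth of order $q$. Moreover, $x_if_i(C(x))\ge2\delta\eta/q$ for all $x$ and $i$.

Let $\mu$ be the law of $\pm f_i$ for a uniform index and a uniform sign. Its mean is zero. A sum of $k$ samples has the form $\sum_ib_if_i$ with integer coefficients $b_i$. Evaluating at $C(x)$, where $x_ib_i=|b_i|$ for all $i$, shows that its supremum norm is at least $(2\delta\eta/q)\sum_i|b_i|$. Each index is drawn exactly once with probability $(1-1/k)^{k-1}\ge1/e$, so $\E|b_i|\ge1/e$. The expected norm of the sample mean is therefore at least $2\delta\eta/(eq)\ge\delta\eta/(2q)$.
\end{proof}

We close with two questions. If constant-query LDCs of polynomial length exist, then Theorem~\ref{thm:general} allows $G$ to be a power of $k$.

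\begin{question}
Does Theorem~\ref{thm:main} hold unconditionally with $G=k^{c}$ for some $c=c(\eps)>0$?
\end{question}

Recomputing each of $q$ coordinates from a check takes about $q^2$ queries, even in the simplest case of our construction.

\begin{question}
Can Corollary~\ref{cor:hierarchy} hold with some unbounded gain $G$ and $q'=O_{\delta,\eta}(q)$?
\end{question}

\end{document}
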